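\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\toll}{\operatorname{toll}}
\newcommand{\travel}{\operatorname{travel}}
\newcommand{\work}{\operatorname{work}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}

\title{Routing a Fixed Number of Vehicles Reduces to\\ Metric TSP in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that any $\alpha$-approximation for the metric traveling salesman problem (TSP) yields an $(\alpha+\eps)$-approximation for covering a graph by a \emph{fixed} number $k$ of routes with prescribed endpoints. The objective may be the total length, the length of the longest route, or any normalized monotone norm of the lengths. The reduction runs in \emph{near-linear} time.

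For min-max $k$-TSP, this gives a ratio below $3/2$ for every fixed $k$, and the problem has the same approximation threshold as TSP. The previous ratio, $\alpha+1-1/k$, dates from 1978. For Path TSP, we obtain a $(3/2+\eps)$-approximation in time $\tilde O(m+n^{1.5})$, whereas the earlier reduction to TSP takes time $n^{f(\eps)}$.
\end{abstract}

\section{Introduction}

The metric traveling salesman problem (TSP) asks for a shortest closed walk through all vertices of a weighted undirected graph. It has a $3/2$-approximation \cite{Chr76,Ser78} and a deterministic $(3/2-10^{-36})$-approximation \cite{KKO21,KKO23}. Many routing problems add a small amount of global structure to TSP. Three classical examples are:
\begin{itemize}
\item \emph{Min-max $k$-TSP:} $k$ vehicles start and end at a depot and together visit all vertices. The longest of their routes is to be minimized.
\item \emph{Path TSP:} one vehicle visits all vertices on its way from a given start to a given destination.
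\item \emph{Ordered TSP:} one closed tour has to visit $k$ given vertices in a given order.
\end{itemize}

For Path TSP, Traub, Vygen, and Zenklusen \cite{TVZ22} proved that the extra structure costs almost nothing in the ratio: an $\alpha$-approximation for TSP gives an $(\alpha+\eps)$-approximation. Their reduction guesses edges of an optimal solution by dynamic programming and takes time $n^{f(\eps)}$.\footnote{Throughout, $n$ and $m$ are the numbers of vertices and edges, and $\tilde O(\cdot)$ hides factors polylogarithmic in $n$. A metric given by its distance matrix is the case $m=\binom n2$.} It controls only the total length of a solution, so it does not address how the length is divided among several vehicles.

For min-max $k$-TSP, Frederickson, Hecht, and Kim \cite{FHK78} cut one $\alpha$-approximate tour into $k$ pieces and obtained the ratio $\alpha+1-1/k$. To our knowledge this is still the best guarantee, even for two vehicles.

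This leaves two questions. Is routing a fixed number of vehicles any harder to approximate than routing one? And can reductions of this kind be made about as fast as reading the input?

\paragraph{Our Result.}
We answer both questions for a common generalization of the three problems, which we call \emph{$k$-Routing}. The input is a connected graph with positive edge lengths and $k$ pairs of vertices $(s_a,t_a)$, not necessarily distinct. A \emph{route} is a sequence of vertices, and its length is the sum of the distances between consecutive entries. A \emph{routing} consists of one route from $s_a$ to $t_a$ for each $a$ such that every vertex lies on some route. Its cost is $N(\ell_1,\dots,\ell_k)$, where $\ell_a$ is the length of route $a$. Here $N$ is a monotone norm with value $1$ on each standard unit vector, and we assume that it can be evaluated in unit time.

\begin{theorem}\label{thm:main}
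Let $\cA$ be an $\alpha$-approximation algorithm for metric TSP. For all $k\ge1$ and $\eps\in(0,1]$, there is a randomized algorithm that with high probability computes an $(\alpha+\eps)$-approximation for $k$-Routing. It takes time $f(k,\eps)\cdot m\log^{O(k)}n$, apart from calls to $\cA$ on graphs that have $O(n\log n)$ vertices and $f(k,\eps)\cdot m\log n$ edges in total. There is also a deterministic reduction with the same ratio that takes time $f(k,\eps)\cdot n^{O(1)}$.
\end{theorem}

\begin{corollary}\label{cor:main}
Fix $k\geq 1$ and $\eps>0$.
\begin{enumerate}
\item $k$-Routing has a deterministic polynomial-time approximation algorithm with ratio less than $3/2$. This covers min-max $k$-TSP, also with a separate depot for each vehicle, and Ordered TSP with $k$ ordered vertices.
\item The infimum of the ratios achievable in polynomial time is the same for min-max $k$-TSP as for metric TSP.
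\item $k$-Routing, and in particular Path TSP, has a randomized $(3/2+\eps)$-approximation algorithm with running time $\tilde O(m+n^{1.5})$.
\end{enumerate}
\end{corollary}

The last bound matches that of Chekuri and Quanrud \cite{CQ18} for TSP, and it is near-linear in the input size when the metric is given as a matrix. The same method gives the ratio $\alpha+\eps$ for capacitated vehicle routing when a fixed number of vehicles suffices (Appendix~\ref{sec:capacities}). Our function $f$ is triply exponential in a polynomial of $k/\eps$, so the algorithm is not practical, and we obtain no improvement when $k$ is unrestricted.

Our proof neither guesses edges of an optimal solution nor uses a linear program. It starts from the rule by which Forster, Nazari, and Probst Gutenberg \cite{FNP23} select the pivots of their incremental distance oracle. We turn this rule into a decomposition of an arbitrary graph into clusters, whose diameters are negligible in total, and a remainder of bounded treewidth. The clusters are passed to $\cA$, and the remainder is solved almost exactly. Section~\ref{sec:overview} explains the ideas and where they come from.

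\paragraph{Prior Work.}
For Path TSP, Hoogeveen's ratio $5/3$ \cite{Hoo91} was first improved by An, Kleinberg, and Shmoys \cite{AKS15}. Later work reached $3/2+\eps$ \cite{TV19}, then $3/2$ \cite{Zen19}, and then $\alpha+\eps$ \cite{TVZ22}. These three algorithms run dynamic programs over cuts, with a linear program or a recursive call in each step. The reduction of \cite{TVZ22} is the result closest to ours. It handles parity and connectivity constraints on a fixed number of vertices, and a prize-collecting counterpart appears in \cite{Li26}. Chekuri and Quanrud \cite{CQ18} suggested fast algorithms for Path TSP as a direction for further work.

For several vehicles with separate depots and the \emph{sum} objective, the ratio $3/2$ is known for a fixed number of depots \cite{XR15}, and $3/2+\eps$ is known in time that is fixed-parameter tractable in this number \cite{DKM23}. For the \emph{min-max} objective with fixed $k$, there is an approximation scheme in the Euclidean plane \cite{MM21}. Ordered TSP has ratios $5/2-2/k$ \cite{BMS13} and $3/2+1/e$ \cite{AMN24,BFMS25}, which hold for unrestricted $k$. For capacitated vehicle routing with unit demands, tour splitting gives $\alpha+1$ \cite{HR85}, and Blauth, Traub, and Vygen \cite{BTV23} improved this by a small constant.

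\section{Overview}\label{sec:overview}

Let $M$ be the weight of a minimum spanning tree. After a simple normalization, $M$ is within a factor $O(k^2)$ of the optimum, so we can afford additive errors of $\delta M$ for a small constant $\delta$.

\paragraph{Review of the pivot rule of \cite{FNP23}.}
Building on Andoni, Stein, and Zhong \cite{ASZ20}, the distance oracle of \cite{FNP23} replaces a graph by a \emph{vertex sparsifier} on a set of pivots. Pivots are created only where they are needed. When a ball around $v$ holds too many vertices, $v$ first tries to adopt a pivot from one of them. If that fails, $v$ becomes a pivot and is paid for by the contents of its ball. Hence there are few pivots, and the remaining balls are small enough for truncated Dijkstra searches. An edge $uv$ is then \emph{projected} to an edge between the pivots of $u$ and $v$, whose length includes both pivot distances.

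\paragraph{Pivots for tours.}
We apply this rule to pieces of a spanning tree instead of single vertices. A ball of radius $r$ is \emph{crowded} if it meets $K$ pieces of length about $r$, where $K$ is a large constant. A pivot of radius $r$ is then paid for by a length of about $Kr$. So the radii of all pivots, over all scales, sum to $O(M/K)$.

The crowded regions are therefore very cheap to cross, even if they are expensive to cover. Where a vehicle enters and leaves such a region matters little, and a closed tour computed by $\cA$ is a good way to cover it. Outside the crowded regions, the metric has bounded doubling dimension. Bartal, Gottlieb, and Krauthgamer \cite{BGK16} also separate regions of high spanning tree weight, but they assume a doubling metric in order to bound the cost of the separation.

\paragraph{Challenges in projecting edges.}
Projection loses a constant factor in \cite{ASZ20,FNP23}, and we can afford only $1+\delta$. A short edge that leaves a large cluster becomes much longer when it is projected, and an optimal solution may use many such edges. It is not clear that random radii help. Overlapping balls can form a cluster that is much wider than each of them, and an edge can be close to boundaries at many scales.

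\paragraph{Growing clusters in proportion to their size.}
We let each cluster expand at a speed equal to the \emph{sum} of the radii of its pivots, merge clusters that reach each other, and stop at a random time. This is a graph version of the ball construction of Jerrard \cite{Jer99} and Sandier \cite{San98} for Ginzburg--Landau vortices, and it resembles moat growing \cite{GW95}. The boundary of a large cluster is expensive to cross, but it passes over each edge quickly. The two effects cancel, and the expected loss is a $\delta$-fraction of the edge length, independently of the number of scales.

\paragraph{From doubling dimension to treewidth.}
The cluster centers form a doubling metric, so they have a $(1+\delta)$-spanner of weight $O(M)$ \cite{Got15,FS20}. We subdivide this spanner into unit edges and cluster a second time. A ball that is not crowded now has only $O(r)$ vertices. Graphs of linear growth have bounded treewidth \cite{CDG23}, and we show that this remains true here once the clusters are contracted. Passing from a light spanner to bounded treewidth by contraction follows the framework of Klein \cite{Kle08}. In that framework the contracted parts have negligible weight, whereas ours may carry almost the whole cost.

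\paragraph{Sharing a cluster among vehicles.}
Each contracted cluster keeps the length of its tour as a divisible \emph{workload}, which the vehicles visiting it may share in any proportion. A share is realized by tour splitting as in \cite{FHK78}. The loss is now only the diameter of the cluster, rather than its distance from the depot. A dynamic program chooses the routes and the shares together.

\section{Preliminaries}

\paragraph{Basic Notation.}
Graphs are connected and undirected, with positive lengths $w$. We write $\dist_H$ for the distance in $H$ and $B_H(v,r)$ for the set of vertices within distance $r$ of $v$. Every route can be expanded into a walk of the same length. For $x\ge0$ we have $\|x\|_\infty\le N(x)\le\|x\|_1$. We use an accuracy parameter $\delta\le1/2$ such that $1/\delta$ is a power of two. The notation $O^*(\cdot)$ hides factors that depend only on $k$ and $\delta$.

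\paragraph{The TSP Algorithm.}
Given a graph, $\cA$ returns a closed walk through all vertices of length at most $\alpha$ times the optimum. We assume $\alpha\le2$, since otherwise we can double a spanning tree instead. Any walk on $n'$ vertices can be shortened to at most $2n'$ edges without changing its endpoints or its vertex set: keep a spanning tree of its multigraph, delete cycles from the remaining edges, and take an Euler walk.

\paragraph{Workloads.}
An \emph{instance} $(H,q)$ is an input to $k$-Routing together with an integer workload $q(v)\ge0$ at each vertex. A \emph{schedule} is a routing together with real shares $q_a(v)\ge0$ such that $\sum_a q_a(v)=q(v)$, and $q_a(v)=0$ unless route $a$ contains $v$. Let $\travel_a$ be the length of route $a$, and let $\work_a=\sum_v q_a(v)$. The \emph{load} of vehicle $a$ is $\travel_a+\work_a$, and the cost of the schedule is the norm $N$ of the load vector. The analysis also uses
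\[
\Psi_a=\alpha\cdot\travel_a+\work_a ,
\]
which is at least the load.

\paragraph{Tools.}
A metric has doubling constant at most $\lambda$ if every ball is covered by $\lambda$ balls of half its radius. We use three known results.

\begin{fact}[\cite{Got15,FS20}]\label{fact:spanner}
Given a metric on $n$ points with doubling constant at most $\lambda$, and $\gamma\in(0,1/2)$, one can deterministically compute a $(1+\gamma)$-spanner that has at most $Cn$ edges and at most $C$ times the weight of a minimum spanning tree. This takes $Cn\log^{O(1)}n$ time and distance evaluations, where $C=((1+\log\lambda)/\gamma)^{O(1+\log\lambda)}$.
\end{fact}

\begin{fact}[\cite{ST93}]\label{fact:haven}
If a graph $Q$ has treewidth at least $\kappa$, then there is a map $\beta$ that assigns to each set $Z$ of at most $\kappa$ vertices a component $\beta(Z)$ of $Q-Z$, such that $Z\subseteq Z'$ implies $\beta(Z')\subseteq\beta(Z)$.
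\end{fact}

\begin{fact}[\cite{Bod96,BH98}]\label{fact:decomposition}
Given an $n$-vertex graph of treewidth at most $t$, one can compute in time $2^{O(t^3)}n$ a rooted binary tree decomposition with $O(n)$ nodes, width at most $3t+2$, and depth $O(\log n)$.
\end{fact}

\paragraph{Miscellaneous.}
Arithmetic operations and sampling a real number take unit time. With every step of a computed route we store an upper bound on its length. The bounds that we prove for computed routes hold for these stored values, so we can compare solutions without computing further distances.

\section{Full Algorithm and Analysis}

Section~\ref{sec:sparsifier} defines our sparsifiers and shows that they preserve the loads. Section~\ref{sec:construction} constructs two of them in succession, and Section~\ref{sec:routing} gives the resulting algorithm. In the first two subsections, all lengths are integers.

\subsection{A Load-Preserving Vertex Sparsifier}\label{sec:sparsifier}

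\begin{definition}[Load-Preserving Vertex Sparsifier]\label{def:sparsifier}
A \emph{clustering} of $H$ is a partition of $V(H)$ in which each cluster $X$ has a \emph{center} $p(X)\in X$ and an integer \emph{size} $\sigma(X)\ge\max_{u,v\in X}\dist_H(u,v)$. We write $X(v)$ for the cluster of $v$ and $p(v)$ for its center. The \emph{toll} of an edge $uv$ is
\[
\toll(uv)=\begin{cases}\sigma(X(u))+\sigma(X(v))&\text{if }X(u)\ne X(v),\\ 0&\text{otherwise.}\end{cases}
\]
A random clustering is \emph{$(\delta,M)$-cheap} if
\begin{enumerate}
\item\label{it:size} $\sum_X\sigma(X)\le\delta M$ always holds, and
\item\label{it:toll} $\mathbb E[\toll(e)]\le\delta\, w(e)$ for every edge $e$.
\end{enumerate}
A \emph{$(\delta,M)$-sparsifier} of $H$ is such a clustering together with a graph $H'$ on the centers for which
\begin{enumerate}\setcounter{enumi}{2}
\item\label{it:lower} $\dist_{H'}(x,y)\ge\dist_H(x,y)$ for all centers $x,y$, and
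\item\label{it:upper} $\dist_{H'}(p(u),p(v))\le(1+\delta)(w(uv)+\toll(uv))$ for every edge $uv$ of $H$.
\end{enumerate}
\end{definition}

A sparsifier turns an instance $(H,q)$ into a \emph{contracted instance} $(H',q')$ as follows. For each cluster $X$, let $H_X$ be the induced graph $H[X]$ together with a \emph{spoke} of length $\sigma(X)$ from $p(X)$ to every other vertex of $X$. Run $\cA$ on $H_X$ to obtain a closed walk $C_X$, which has length zero if $|X|=1$. Set
\[
q'(p(X))=w(C_X)+\sum_{v\in X}q(v),
\]
and let vehicle $a$ travel from $p(s_a)$ to $p(t_a)$.

\begin{theorem}\label{thm:transfer}
Let $(H',q')$ be obtained from $(H,q)$ by a $(\delta,M)$-sparsifier.
\begin{enumerate}
\item[(a)] Fix a schedule of $(H,q)$ before the clustering is sampled. Then $(H',q')$ has a schedule with $\Psi'_a\le\Psi_a+\Delta_a$ for all $a$, where $\Delta_a\ge0$ and $\mathbb E[\Delta_a]\le5\delta\Psi_a+4\delta M$.
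\item[(b)] Any schedule of $(H',q')$ can be converted in $O^*(1)$ times linear time into a schedule of $(H,q)$, increasing each load by at most $4\delta M$.
\end{enumerate}
\end{theorem}

\paragraph{Projecting a Schedule.}
We prove part (a). Expand route $a$ into a walk $W_a$. Let $i_{a,X}$ be the total length of its steps inside the cluster $X$. Let $o_a$ be the total length of its steps between different clusters, and let $T_a$ be their total toll. Then $\travel_a=o_a+\sum_X i_{a,X}$ and $\mathbb E[T_a]\le\delta\travel_a$.

Let $n_{a,X}$ be the number of maximal subwalks of $W_a$ inside $X$, including those that consist of a single vertex. Except for the first subwalk of $W_a$, each is entered by an edge whose toll includes $\sigma(X)$. By Item~\ref{it:size},
\begin{equation}\label{eq:visits}
\sum_X n_{a,X}\,\sigma(X)\le T_a+\delta M .
\end{equation}

The maximal subwalks of all vehicles inside $X$ cover $X$. Joining both ends of each to $p(X)$ by spokes gives a closed walk through all vertices of $H_X$. Therefore
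\begin{equation}\label{eq:tour}
w(C_X)\le\alpha\sum_a\bigl(i_{a,X}+2n_{a,X}\,\sigma(X)\bigr).
\end{equation}

In $H'$, let vehicle $a$ visit the centers of the clusters that $W_a$ visits, in the same order. This covers all centers, and Item~\ref{it:upper} gives
\begin{equation}\label{eq:travel}
\travel'_a\le(1+\delta)(o_a+T_a).
\end{equation}
At $p(X)$, offer vehicle $a$ the share $\alpha(i_{a,X}+2n_{a,X}\sigma(X))+\sum_{v\in X}q_a(v)$. This is zero if $W_a$ avoids $X$. By \eqref{eq:tour}, the offers sum to at least $q'(p(X))$, so we can decrease them to valid shares. Using \eqref{eq:visits} and \eqref{eq:travel},
\[
\Psi'_a\le\alpha(1+\delta)(o_a+T_a)+\alpha\sum_X i_{a,X}+2\alpha(T_a+\delta M)+\work_a\le\Psi_a+\Delta_a ,
\]
where
\begin{equation}\label{eq:Delta}
\Delta_a=\alpha\delta\travel_a+4\alpha T_a+2\alpha\delta M .
\end{equation}
Since $\alpha\le2$, we have $\mathbb E[\Delta_a]\le5\delta\alpha\travel_a+4\delta M\le5\delta\Psi_a+4\delta M$.

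\paragraph{Lifting a Schedule.}
We prove part (b). By Item~\ref{it:lower}, a route of $H'$ is no longer when viewed as a route of $H$. Prepending $s_a$ and appending $t_a$ adds at most $2\delta M$.

Fix a cluster $X$. Imagine traversing $C_X$ at unit speed and pausing for time $q(v)$ at the first visit to each vertex $v$. This takes time $q'(p(X))$. Cut this period into consecutive closed intervals, one for each vehicle whose route contains $p(X)$, with lengths equal to their shares.

Vehicle $a$ receives the visits that meet its interval, and the parts of the pauses that lie in its interval. At its first stop at $p(X)$, it moves to the first of these visits, follows $C_X$ to the last, and returns to $p(X)$. If it received no visit, it does nothing. No edge of $H_X$ is shorter than the distance of its endpoints in $H$, so the travel and work of this detour total at most $q'_a(p(X))+2\sigma(X)$.

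The intervals cover the whole period, so every vertex of $X$ is visited and all its work is assigned. By Item~\ref{it:size}, the detours increase each load by at most $2\delta M$. This proves Theorem~\ref{thm:transfer}.\qed

\subsection{An Algorithm for Computing the Sparsifiers}\label{sec:construction}

This subsection proves that two rounds of sparsification lead to bounded treewidth.

\begin{theorem}\label{thm:hierarchy}
Let $H_1$ have $n$ vertices, $m$ edges, and a minimum spanning tree of weight $M=O^*(n)$. In time $O^*(m\log^{O(1)}n)$, one can sample a $(\delta,M)$-sparsifier $H_2$ of $H_1$ and then, given $H_2$, a $(\delta,M)$-sparsifier $H_3$ of $H_2$. Both graphs have $O^*(n)$ edges, each of length $O^*(n)$, and $H_3$ has treewidth $O^*(1)$.
\end{theorem}

Both rounds use the same clustering procedure, Algorithm~\ref{alg:cluster}. We describe it for a graph $H$ with at least two vertices and minimum spanning tree weight $M_H$, and an accuracy $\theta\in(0,1)$. A graph with one vertex is its own sparsifier.

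\paragraph{Parameters.}
Let $K=\lceil104\,e^{4/\theta}/\theta\rceil$. Follow an Euler tour of the doubled minimum spanning tree at unit speed, and let $\operatorname{pos}(v)$ be the time of the first visit to $v$. The positions are distinct integers in $[0,2^J)$, where $2M_H\le2^J<4M_H$. They satisfy $\dist_H(u,v)\le|\operatorname{pos}(u)-\operatorname{pos}(v)|$.

For $j\ge0$, a \emph{$j$-cell} is a nonempty set of the form $\{v:\operatorname{pos}(v)\in I\}$, where $I=[z2^j,(z+1)2^j)$ for an integer $z$. We call $I$ the interval of the cell. A $j$-cell has at most $2^j$ vertices and diameter less than $2^j$. A vertex $v$ is \emph{$j$-crowded} if $B_H(v,4\cdot2^j)$ meets at least $K$ different $j$-cells. For $j\ge J$ there is only one $j$-cell, so no vertex is $j$-crowded.

\begin{algorithm}[ht]
\DontPrintSemicolon
\For{$j=J-1,\dots,0$}{
 \ForEach{$j$-crowded vertex $v$}{
  Choose $K$ different $j$-cells that meet $B_H(v,4\cdot2^j)$.\;
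  \If{none of their intervals intersects a claimed interval}{
   Create a pivot of radius $2^j$ at $v$ and claim these $K$ intervals.\;
  }
 }
}
Sample $\tau^*\in[13,\,13e^{4/\theta}]$ with density $\theta/(4\tau)$.\;
Start with singleton clusters and $y_v=0$ for all $v$. Let $\rho(X)$ be the sum of the radii of the pivots in $X$.\;
\For{time $\tau$ increasing continuously from $0$ to $\tau^*$}{
 Increase each $y_v$ at rate $\rho(X(v))$.\;
 Whenever an edge $uv$ has $X(u)\ne X(v)$ and $y_u\ge w(uv)$, merge $X(u)$ and $X(v)$.\;
}
\Return the clusters, with arbitrary centers and sizes $\sigma(X)=\lfloor2\tau^*\rho(X)\rfloor$.
\caption{$\textsc{Cluster}(H,\theta)$}\label{alg:cluster}
\end{algorithm}

\paragraph{Selecting Pivots.}
The first loop of the algorithm is our version of the rule of \cite{FNP23}.

\begin{claim}\label{clm:pivots}
The radii of all pivots sum to at most $4M_H/K$. If $v$ is $j$-crowded, then there is a pivot $x$ of some radius $r$ with $B_H(v,4\cdot2^j)\subseteq B_H(x,13r)$.
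\end{claim}
\begin{proof}
A pivot of radius $r$ claims intervals of total length $Kr$. The claimed intervals are disjoint and lie in $[0,2^J)$, which gives the first statement.

The second statement is clear if $v$ becomes a pivot in iteration $j$. Otherwise, one of its intervals $I$ intersects an interval $I'$ that was claimed earlier by a pivot $x$ of radius $r\ge2^j$. The intervals are dyadic, so $I\subseteq I'$. Hence the cell of $I'$ has one vertex within distance $4\cdot2^j$ of $v$ and one within distance $4r$ of $x$. Its diameter is less than $r$, so $\dist_H(v,x)\le9r$. The inclusion follows.
\end{proof}

\paragraph{Growing Clusters.}
The next invariant shows that the sizes are valid.

\begin{claim}\label{clm:diameter}
At every time $\tau$, any two vertices $b,c$ of a cluster $X$, possibly equal, satisfy
\[
\dist_H(b,c)+y_b+y_c\le2\tau\rho(X).
\]
\end{claim}
\begin{proof}
Both sides are zero initially, and between merges both grow at rate $2\rho(X)$. Suppose that $X$ and $Y$ merge because of an edge $uv$ with $u\in X$, $v\in Y$, and $y_u\ge w(uv)$. For pairs inside $X$ or inside $Y$, the right side can only increase. For $b\in X$ and $c\in Y$,
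\[
\dist_H(b,c)+y_b+y_c\le\bigl(\dist_H(b,u)+y_b+y_u\bigr)+\bigl(\dist_H(v,c)+y_c\bigr)\le2\tau\rho(X)+2\tau\rho(Y).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:cluster}
$\textsc{Cluster}(H,\theta)$ returns a $(\theta,M_H)$-cheap clustering whose clusters induce connected subgraphs. If $v$ is $j$-crowded, then $B_H(v,4\cdot2^j)$ lies in a single cluster. The running time is $K|E(H)|\log^{O(1)}(K|E(H)|M_H)$.
\end{lemma}
\begin{proof}
Clusters merge along edges, so they are connected. Distances are integers, so Claim~\ref{clm:diameter} shows that $\sigma(X)$ bounds the diameter of $X$. By Claim~\ref{clm:pivots},
\[
\sum_X\sigma(X)\le26e^{4/\theta}\cdot4M_H/K\le\theta M_H .
\]

Next, fix an edge $uv$, and write $X_\tau(u)$ for the cluster of $u$ at time $\tau$. If we let the growth continue forever, then $u$ and $v$ lie in different clusters during an initial period $[0,\tau_1)$, where $\tau_1$ may be infinite. Throughout this period $y_u<w(uv)$. The expected contribution of the cluster of $u$ to the toll is thus at most
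\[
\int_0^{\tau_1}2\tau\rho(X_\tau(u))\cdot\frac{\theta}{4\tau}\,d\tau=\frac\theta2\int_0^{\tau_1}\rho(X_\tau(u))\,d\tau\le\frac\theta2\,w(uv).
\]
The same holds for $v$, so $\mathbb E[\toll(uv)]\le\theta w(uv)$.

Now let $x$ be a pivot of radius $r$. Once a vertex $u$ is in the cluster of $x$, the value $y_u$ grows at rate at least $r$. So each neighbor $v$ of $u$ joins this cluster within additional time $w(uv)/r$. By induction along shortest paths, the cluster of $x$ contains $B_H(x,\tau r)$ at time $\tau$. Since $\tau^*\ge13$, Claim~\ref{clm:pivots} gives the statement on crowded vertices.

It remains to bound the time. For each $j$, run Dijkstra's algorithm from all $j$-cells at once, labeling each search by its cell and truncating it at distance $4\cdot2^j$. Each vertex accepts and forwards only the first $K$ distinct labels that reach it. If a label is blocked on a shortest path to $v$, then $K$ other cells are at least as close to $v$. So $v$ receives $K$ labels exactly if it is $j$-crowded. An interval is tested by looking up itself and its at most $J$ dyadic ancestors in a search tree of claimed intervals.

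For the growth phase, each cluster $X$ keeps its outgoing edges $uv$ in a heap with keys $w(uv)-y_u$. All these keys decrease at the same rate $\rho(X)$, so one offset per heap represents the change. A global heap holds the next event of each cluster with $\rho(X)>0$. An edge that has become internal is discarded when it is extracted. In a merge, we move the entries of the cluster of smaller total degree into the other heap. Each entry moves $O(\log|E(H)|)$ times.
\end{proof}

\paragraph{The First Sparsifier.}
Run $\textsc{Cluster}(H_1,\delta)$. Let $U$ be the set of centers, and write $d=\dist_{H_1}$. By Lemma~\ref{lem:cluster}, for every vertex $v$ and every $j\ge0$,
\begin{equation}\label{eq:dichotomy}
B_{H_1}(v,4\cdot2^j)\text{ contains at most one center or meets fewer than $K$ different $j$-cells.}
\end{equation}

\begin{lemma}\label{lem:first}
In time $O^*(m\log^{O(1)}n)$, one can compute a graph $H_2$ on $U$ with $d\le\dist_{H_2}\le(1+\delta)d$ on $U$. It has $O^*(n)$ edges and total length at most $C'M$, where $C'\geq1$ depends only on $\delta$.
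\end{lemma}
\begin{proof}
We first show that the centers in any ball of radius $r$ are covered by $K$ sets of diameter at most $r/2$. Take the least $j\ge0$ with $4\cdot2^j\ge r$. Then either $j=0$ and the $j$-cells are singletons, or $2^j<r/2$. In both cases \eqref{eq:dichotomy} gives the cover.

To apply Fact~\ref{fact:spanner}, we need a metric close to $d$ that we can evaluate quickly. We use truncated distance coordinates, a standard way to embed doubling metrics into $\ell_\infty$ (cf.\ \cite{Nei16}). Let $\gamma=\delta/8$ and $R_j=2^j/\gamma$. For $0\le j\le J$, let $L_j$ contain one center from each $j$-cell that has one. For $u,v\in U$, define
\[
d'(u,v)=\max_{0\le j\le J}\ \max_{x\in L_j}\ \bigl|\min\{d(u,x),R_j\}-\min\{d(v,x),R_j\}\bigr| .
\]
This function is symmetric, obeys the triangle inequality, and satisfies $d'\le d$.

We claim that $d'\ge(1-4\gamma)d$. Given $u\ne v$, take the least $j\geq0$ with $R_j\ge d(u,v)$. We have $j\le J$ because $d(u,v)\le M$. Let $x\in L_j$ lie in the $j$-cell of $u$. If $j=0$, then $x=u$ and the term of $x$ equals $d(u,v)$. Otherwise $2^j<2\gamma\, d(u,v)$, and the term of $x$ is at least $d(u,v)-2\cdot2^j\ge(1-4\gamma)d(u,v)$.

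In particular, $d'$ is a metric with $d/2\le d'\le d$. Applying the above cover twice shows that its doubling constant is at most $K^2$.

To evaluate $d'$, write $R_j=4\cdot2^{j'}$ and note that a $j'$-cell is the union of at most $2/\delta$ different $j$-cells. By \eqref{eq:dichotomy}, every vertex of $H_1$ is within distance $R_j$ of at most $2K/\delta$ members of $L_j$. So we can run Dijkstra's algorithm from every $x\in L_j$, truncated at radius $R_j$, in total time $O^*(m\log n)$. Only the members of $L_j$ within distance $R_j$ of $u$ or $v$ contribute to $d'(u,v)$. An evaluation therefore takes time $O^*(\log n)$.

Compute a $(1+\gamma)$-spanner of $(U,d')$ by Fact~\ref{fact:spanner}. Let $H_2$ be this spanner with lengths $\lfloor d'(u,v)/(1-4\gamma)\rfloor$. Each such length is at least the integer $d(u,v)$. Hence
\[
d\le\dist_{H_2}\le\frac{1+\gamma}{1-4\gamma}\,d\le(1+\delta)d .
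\]
Connecting the centers in the order of their positions shows that $(U,d')$ has a spanning tree of weight at most $2M$. So $H_2$ has total length at most $4CM$.
\end{proof}

Since $d(p(u),p(v))\le w(uv)+\toll(uv)$ for every edge $uv$, the graph $H_2$ is a $(\delta,M)$-sparsifier of $H_1$.

\paragraph{The Second Sparsifier.}
Subdivide each edge of $H_2$ into edges of length one, and call the result $\widehat H$. It has at most $C'M=O^*(n)$ edges. Run $\textsc{Cluster}(\widehat H,\delta/C')$, which returns a $(\delta,M)$-cheap clustering. From here on, $K$, $J$, and the cells refer to this second run. Let $Q$ be obtained from $\widehat H$ by contracting every cluster.

\begin{lemma}\label{lem:treewidth}
The treewidth of $Q$ is less than $K^2+K$.
\end{lemma}
\begin{proof}
Suppose not, and take $\beta$ from Fact~\ref{fact:haven} with $\kappa=K^2+K$. Let $\hat\beta(Z)\subseteq V(\widehat H)$ be the union of the clusters in $\beta(Z)$. This set is connected in $\widehat H$, because clusters are connected. Call a level $j$ \emph{confining} if there is a set $Z$ of at most $K$ clusters such that $\hat\beta(Z)$ meets at most $K$ different $j$-cells.

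Level $J$ is confining, with $Z=\emptyset$. Level $0$ is not. Indeed, $0$-cells are singletons, so $\beta(Z)$ would have at most $K$ clusters. Then $\beta(Z\cup\beta(Z))$ would be nonempty, contained in $\beta(Z)$, and disjoint from $\beta(Z)$. We obtain a contradiction by showing that if $j\ge1$ is confining, then so is $j-1$.

Let $Z$ be a witness for $j$. For each $j$-cell $A$ that meets $\hat\beta(Z)$, choose $v_A\in A$ and let $B_A=B_{\widehat H}(v_A,4\cdot2^{j-1})$. Note that $A\subseteq B_A$. We define a set $Z_A$ of at most $K$ clusters.
\begin{itemize}
\item If $v_A$ is $(j-1)$-crowded, let $Z_A$ consist of the one cluster that contains $B_A$.
\item Otherwise, $B_A$ meets fewer than $K$ different $(j-1)$-cells, so $|B_A|<K2^{j-1}$. Hence there is an integer $r_A\in[2^j,2^{j+1}]$ such that fewer than $K$ vertices are at distance exactly $r_A$ from $v_A$. Let $Z_A$ consist of the clusters of these vertices.
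\end{itemize}
The set $Z'=Z\cup\bigcup_AZ_A$ has size at most $\kappa$. Pick $u\in\hat\beta(Z')\subseteq\hat\beta(Z)$, and let $A$ be its $j$-cell. The cluster of $u$ is not in $Z_A$, so $A$ falls under the second case.

The set $\hat\beta(Z_A)$ contains $u$, which is at distance less than $2^j\le r_A$ from $v_A$. It is connected and has no vertex at distance exactly $r_A$ from $v_A$. As all edges have length one, it lies in $B_A$. Thus it meets fewer than $K$ different $(j-1)$-cells, and $j-1$ is confining.
\end{proof}

\paragraph{Putting it all together.}
We can now finish the construction.

\begin{proof}[Proof of Theorem~\ref{thm:hierarchy}]
It remains to define $H_3$. Intersect the clusters of $\widehat H$ with $U$, discard the empty sets, keep the sizes, and choose new centers. This is a clustering of $H_2$. If an edge $uv$ of $H_2$ joins different clusters, then its subdivided path leaves the cluster of $u$ and enters the cluster of $v$. Its toll is thus at most the sum of the tolls along that path. So the clustering is $(\delta,M)$-cheap.

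For each such edge $uv$, put the projected edge $p(u)p(v)$ of length $w(uv)+\toll(uv)$ into $H_3$. Among parallel edges keep a shortest one. Item~\ref{it:upper} of Definition~\ref{def:sparsifier} is immediate. Item~\ref{it:lower} holds since $\dist_{H_2}(p(u),p(v))\le w(uv)+\toll(uv)$.

Clusters of $\widehat H$ are connected. So a cluster that meets the subdivided path of $uv$ either contains $u$ or $v$, or lies in the interior of this path. The edges of $H_3$ therefore correspond to paths in $Q$ whose interiors are disjoint from each other and from all clusters that meet $U$. Thus $H_3$ is a minor of $Q$, and Lemma~\ref{lem:treewidth} bounds its treewidth. The size and time bounds follow from Lemmas~\ref{lem:cluster} and~\ref{lem:first}.
\end{proof}

\subsection{The Routing Algorithm}\label{sec:routing}

The last ingredient is a routine dynamic program, whose proof is in Appendix~\ref{sec:dp}.

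\begin{lemma}\label{lem:dp}
Consider an instance with at most $n$ vertices, treewidth $O^*(1)$, and integer lengths and workloads bounded by $O^*(n^{O(1)})$. A schedule whose cost is within a factor $1+O(k^2\delta)$ of the optimum can be computed deterministically in time $O^*(n\log^{O(k)}n)$.
\end{lemma}

\begin{algorithm}[ht]
\DontPrintSemicolon
Normalize $G$ to a graph $H_1$ as described below, and set $q_1=0$.\;
Sample $H_2$ and $H_3$ by Theorem~\ref{thm:hierarchy}.\;
Using $\cA$, form the contracted instances $(H_2,q_2)$ and $(H_3,q_3)$.\;
Solve $(H_3,q_3)$ by Lemma~\ref{lem:dp}.\;
\Return the routing obtained by applying Theorem~\ref{thm:transfer}(b) twice.
\caption{$\textsc{Route}(G,\delta)$}\label{alg:route}
\end{algorithm}

We prove Theorem~\ref{thm:main} by analyzing Algorithm~\ref{alg:route} with $\delta=\Theta(\eps/k^3)$, where the constant is sufficiently small. Let $\OPT$ be the optimal cost in $G$.

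\paragraph{Normalizing the Input.}
Call the vertices $s_a,t_a$ terminals. Let $F$ be the minimum weight of a forest that connects every vertex to a terminal, and let $\Lambda=F+\sum_a\dist_G(s_a,t_a)$. Each of the two terms is at most the total length of an optimal routing, which is at most $k\OPT$. Conversely, the shortest paths and the doubled forest give a routing of total length at most $2\Lambda$. Therefore
\[
\Lambda/(2k)\le\OPT\le2\Lambda .
\]
The case $\Lambda=0$ is trivial. Otherwise, scale all lengths so that $\Lambda=n/\delta$. Delete the edges longer than $7\Lambda$, join $s_1$ to every other terminal by a new edge of length $7\Lambda$, and round all lengths up to integers. The resulting graph $H_1$ is connected, and its minimum spanning tree has weight
\[
M\le F+14k\Lambda+n\le16k\Lambda\le32k^2\OPT .
\]
In particular, $M=O^*(n)$.

An optimal routing of $G$ can be taken to consist of walks with at most $2n$ edges each, and it uses no deleted edge. Rounding adds at most $2n=2\delta\Lambda$ to each walk. So $H_1$ has a routing with length vector $\ell^*$ such that $N(\ell^*)\le(1+4k^2\delta)\OPT$. In the other direction, a routing of $H_1$ of cost at most $(\alpha+\eps)\OPT\le6\Lambda$ does not use any new edge. Its cost in $G$ is therefore no larger.

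\paragraph{Upper Bounding the Cost.}
Viewed as a schedule of $(H_1,q_1)$, the above routing has $\Psi_a=\alpha\ell^*_a$. Apply Theorem~\ref{thm:transfer}(a) to it. Then condition on the first sparsifier and its tours, and apply the theorem again. We obtain a schedule of $(H_3,q_3)$ with
\[
\Psi''_a\le\alpha\ell^*_a+\Delta_a+\Delta'_a ,
\]
where $\Delta_a,\Delta'_a\ge0$ and
\[
\mathbb E[\Delta_a]\le5\delta\alpha\ell^*_a+4\delta M,\qquad
\mathbb E[\Delta'_a]\le5\delta\bigl(\alpha\ell^*_a+\mathbb E[\Delta_a]\bigr)+4\delta M .
\]
Note that the factor $\alpha$ appears only once, although $\cA$ is used in both rounds.

The sum $\sum_a(\Delta_a+\Delta'_a)$ has expectation $O(k^3\delta)\OPT$. By Markov's inequality, it is at most twice this bound with probability at least $1/2$. The loads are at most $\Psi''_a$, so in this event the schedule costs at most
\[
\alpha N(\ell^*)+\sum_a(\Delta_a+\Delta'_a)\le\bigl(\alpha+O(k^3\delta)\bigr)\OPT .
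\]
Lemma~\ref{lem:dp} loses a factor $1+O(k^2\delta)$, and the two lifts add at most $8k\delta M=O(k^3\delta)\OPT$. The returned routing thus costs at most $(\alpha+\eps)\OPT$. We repeat the algorithm $O(\log n)$ times and keep the routing with the least stored cost.

\paragraph{Runtime Analysis.}
The normalization needs one spanning tree computation and $k$ runs of Dijkstra's algorithm. In one repetition, the graphs passed to $\cA$ have at most $2n$ vertices and $O^*(m)$ edges in total. All workloads are $O^*(n^2)$, so Lemma~\ref{lem:dp} applies. The time bound now follows from Theorems~\ref{thm:transfer} and~\ref{thm:hierarchy} and Lemma~\ref{lem:dp}.

\paragraph{Removing the Randomness.}
The only random choices are the two stopping times. In each run of Algorithm~\ref{alg:cluster}, the partition changes $O^*(n)$ times. For each partition, we try the least admissible $\tau^*$ that produces it. This choice can only decrease the tolls, and hence the quantities in \eqref{eq:Delta}. So in each round, one of the choices makes the total error at most its expectation. We try all $O^*(n^2)$ combinations.

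The event times have polynomial bit length, since each merge multiplies their common denominator by at most one integer $\rho(X)$. Finally, $\log^{O(k)}n=O^*(n)$. This proves Theorem~\ref{thm:main}.\qed

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Min-max $k$-TSP is the case in which $s_a=t_a$ is the depot of vehicle $a$ and $N=\|\cdot\|_\infty$. Path TSP is the case $k=1$. Ordered TSP with vertices $v_1,\dots,v_k$ is the case of the pairs $(v_1,v_2),\dots,(v_k,v_1)$ and $N=\|\cdot\|_1$. In all cases, surplus visits can be skipped by the triangle inequality.

The first statement follows from the deterministic reduction with the algorithm of \cite{KKO23} and $\eps=10^{-37}$.

For the second statement, Theorem~\ref{thm:main} gives one direction. For the other, take $k$ copies of a TSP instance and identify the copies of one vertex to form the depot. The min-max optimum is at most the TSP optimum. In any solution, the parts of the walks inside one copy form a tour of that copy. The shortest of these $k$ tours is no longer than the longest route.

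For the third statement, let $\cA$ be the algorithm of Chekuri and Quanrud \cite{CQ18}. With high probability, it computes a $(3/2+\eps)$-approximate tour in time $\tilde O(m/\eps^2+n^{1.5}/\eps^3)$. We repeat each call $O(\log n)$ times and keep the shortest tour, so that all calls succeed with high probability, including those on small clusters. Rescaling $\eps$ completes the proof.
\end{proof}

\begin{thebibliography}{BFMS25}\small
\bibitem[AKS15]{AKS15} H.-C. An, R. Kleinberg, D. Shmoys. Improving Christofides' algorithm for the $s$-$t$ path TSP. \emph{J. ACM}, 2015.
\bibitem[AMN24]{AMN24} S. Armbruster, M. Mnich, M. N\"agele. A $(3/2+1/e)$-approximation algorithm for ordered TSP. \emph{APPROX}, 2024.
\bibitem[ASZ20]{ASZ20} A. Andoni, C. Stein, P. Zhong. Parallel approximate undirected shortest paths via low hop emulators. \emph{STOC}, 2020.
\bibitem[BFMS25]{BFMS25} M. B\"ohm, Z. Friggstad, T. M\"omke, J. Spoerhase. Approximating traveling salesman problems using a bridge lemma. \emph{SODA}, 2025.
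\bibitem[BGK16]{BGK16} Y. Bartal, L.-A. Gottlieb, R. Krauthgamer. The traveling salesman problem: low-dimensionality implies a polynomial time approximation scheme. \emph{SIAM J. Comput.}, 2016.
\bibitem[BH98]{BH98} H. Bodlaender, T. Hagerup. Parallel algorithms with optimal speedup for bounded treewidth. \emph{SIAM J. Comput.}, 1998.
\bibitem[BMS13]{BMS13} H.-J. B\"ockenhauer, T. M\"omke, M. Steinov\'a. Improved approximations for TSP with simple precedence constraints. \emph{J. Discrete Algorithms}, 2013.
\bibitem[Bod96]{Bod96} H. Bodlaender. A linear-time algorithm for finding tree-decompositions of small treewidth. \emph{SIAM J. Comput.}, 1996.
\bibitem[BTV23]{BTV23} J. Blauth, V. Traub, J. Vygen. Improving the approximation ratio for capacitated vehicle routing. \emph{Math. Program.}, 2023.
\bibitem[CDG+23]{CDG23} R. Campbell, M. Distel, J. P. Gollin, D. Harvey, K. Hendrey, R. Hickingbotham, B. Mohar, D. Wood. Graphs of linear growth have bounded treewidth. \emph{Electron. J. Combin.}, 2023.
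\bibitem[Chr76]{Chr76} N. Christofides. Worst-case analysis of a new heuristic for the travelling salesman problem. Technical report, Carnegie Mellon University, 1976.
\bibitem[CQ18]{CQ18} C. Chekuri, K. Quanrud. Fast approximations for Metric-TSP via linear programming. arXiv:1802.01242, 2018.
\bibitem[DKM23]{DKM23} M. Deppert, M. Kaul, M. Mnich. A $(3/2+\eps)$-approximation for multiple TSP with a variable number of depots. \emph{ESA}, 2023.
\bibitem[FHK78]{FHK78} G. Frederickson, M. Hecht, C. Kim. Approximation algorithms for some routing problems. \emph{SIAM J. Comput.}, 1978.
\bibitem[FNP23]{FNP23} S. Forster, Y. Nazari, M. Probst Gutenberg. Deterministic incremental APSP with polylogarithmic update time and stretch. \emph{STOC}, 2023. arXiv:2211.04217.
\bibitem[FS20]{FS20} A. Filtser, S. Solomon. The greedy spanner is existentially optimal. \emph{SIAM J. Comput.}, 2020.
\bibitem[Got15]{Got15} L.-A. Gottlieb. A light metric spanner. \emph{FOCS}, 2015.
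\bibitem[GW95]{GW95} M. Goemans, D. Williamson. A general approximation technique for constrained forest problems. \emph{SIAM J. Comput.}, 1995.
\bibitem[Hoo91]{Hoo91} J. Hoogeveen. Analysis of Christofides' heuristic: some paths are more difficult than cycles. \emph{Oper. Res. Lett.}, 1991.
\bibitem[HR85]{HR85} M. Haimovich, A. Rinnooy Kan. Bounds and heuristics for capacitated routing problems. \emph{Math. Oper. Res.}, 1985.
\bibitem[Jer99]{Jer99} R. Jerrard. Lower bounds for generalized Ginzburg--Landau functionals. \emph{SIAM J. Math. Anal.}, 1999.
\bibitem[KKO21]{KKO21} A. Karlin, N. Klein, S. Oveis Gharan. A (slightly) improved approximation algorithm for metric TSP. \emph{STOC}, 2021.
\bibitem[KKO23]{KKO23} A. Karlin, N. Klein, S. Oveis Gharan. A deterministic better-than-3/2 approximation algorithm for metric TSP. \emph{IPCO}, 2023.
\bibitem[Kle08]{Kle08} P. Klein. A linear-time approximation scheme for TSP in undirected planar graphs with edge-weights. \emph{SIAM J. Comput.}, 2008.
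\bibitem[Li26]{Li26} H. Li. Reducing prize-collecting stroll and related routing problems to prize-collecting TSP. arXiv:2606.18157, 2026.
\bibitem[MM21]{MM21} M. Monroe, D. Mount. A PTAS for the min-max Euclidean multiple TSP. arXiv preprint, 2021.
\bibitem[Nei16]{Nei16} O. Neiman. Low dimensional embeddings of doubling metrics. \emph{Theory Comput. Syst.}, 2016.
\bibitem[San98]{San98} E. Sandier. Lower bounds for the energy of unit vector fields and applications. \emph{J. Funct. Anal.}, 1998.
\bibitem[Ser78]{Ser78} A. Serdyukov. On some extremal walks in graphs (in Russian). \emph{Upravlyaemye Sistemy}, 1978.
\bibitem[ST93]{ST93} P. Seymour, R. Thomas. Graph searching and a min-max theorem for tree-width. \emph{J. Combin. Theory Ser. B}, 1993.
\bibitem[TV19]{TV19} V. Traub, J. Vygen. Approaching 3/2 for the $s$-$t$-path TSP. \emph{J. ACM}, 2019.
\bibitem[TVZ22]{TVZ22} V. Traub, J. Vygen, R. Zenklusen. Reducing path TSP to TSP. \emph{SIAM J. Comput.}, 2022.
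\bibitem[XR15]{XR15} Z. Xu, B. Rodrigues. A 3/2-approximation algorithm for the multiple TSP with a fixed number of depots. \emph{INFORMS J. Comput.}, 2015.
\bibitem[Zen19]{Zen19} R. Zenklusen. A 1.5-approximation for path TSP. \emph{SODA}, 2019.
\end{thebibliography}

\appendix

\section{Solving Instances of Bounded Treewidth}\label{sec:dp}

\begin{proof}[Proof of Lemma~\ref{lem:dp}]
Let $c^*$ be the optimal cost. We first discretize schedules. A \emph{plan} specifies, for each vehicle $a$,
\begin{itemize}
\item a vertex set $V_a$ that contains $s_a$ and $t_a$,
\item multiplicities $x_a(e)\in\{0,1,2\}$, which are zero unless both ends of $e$ are in $V_a$, and
\item fractions $z_a(v)\in\{0,\delta,2\delta,\dots,1\}$, which are zero outside $V_a$.
\end{itemize}
We require $\sum_az_a(v)\ge1$ for every $v$, which in particular forces every vertex to be covered. The plan is \emph{valid} if each multigraph $(V_a,x_a)$ is connected and its set of odd-degree vertices is $\{s_a\}\triangle\{t_a\}$. The load of $a$ in the plan is $\sum_ex_a(e)w(e)+\sum_vz_a(v)q(v)$.

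A valid plan yields a schedule with no larger loads, by taking Euler walks and decreasing the shares. Conversely, expand an optimal schedule into walks, and subtract two from any multiplicity above two until none remains. Round each fraction $q_a(v)/q(v)$ up to a multiple of $\delta$. If $q(v)=0$, set $z_a(v)=1$ for one vehicle that visits $v$. Each load grows by at most $\delta\sum_vq(v)\le\delta kc^*$. So some valid plan costs at most $(1+k^2\delta)c^*$.

Take a tree decomposition of depth $D=O(\log n)$ from Fact~\ref{fact:decomposition}, and add all terminals to all bags. Assign each vertex and each edge to one node whose bag contains it. A \emph{partial plan} at a node $b$ specifies the sets $V_a$ on the vertices in the bags of the subtree of $b$. It also specifies $x_a$ and $z_a$ for the edges and vertices assigned to this subtree, subject to the conditions on plans. It is \emph{admissible} if, for each $a$, all vertices outside the bag of $b$ have even degree and every component meets the bag of $b$.

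The \emph{signature} of a partial plan records, for each $a$, the bag vertices in $V_a$, the parities of their degrees, and their partition into components. There are $O^*(1)$ signatures. A vertex that occurs in the subtree but not in the bag has no edge assigned outside the subtree. Therefore an admissible partial plan restricts to admissible partial plans at the children. Conversely, the signatures at the children and the $O^*(1)$ choices at $b$ determine whether their combination is consistent and admissible, and they determine its signature. Loads add up under this combination. Every valid plan is admissible at the root, where validity can be read from the signature.

We process the nodes from the leaves upward and combine all stored partial plans of the children with all choices at the node. We group the results by their signature and by the values $\lfloor\log_{1+\delta/(D+1)}\ell_a\rfloor$ of their loads $\ell_a$, treating load zero as a separate value. We keep one member of each group, with pointers to its parts. Nonzero loads lie between $\delta$ and $O^*(n^{O(1)})$, so there are $O^*(\log^{2k}n)$ groups. This gives the time bound.

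By induction on the height $h$ of a node, every admissible partial plan has a stored counterpart with the same signature whose loads are larger by a factor of at most $(1+\delta/(D+1))^{h+1}$. At the root this factor is at most $e^\delta$. The best stored valid plan therefore costs at most $e^\delta(1+k^2\delta)c^*$.
\end{proof}

\section{Handling Vehicle Capacities}\label{sec:capacities}

In capacitated vehicle routing with unit demands, every vertex other than the depot is a customer. We seek closed routes from the depot, of minimum total length, and an assignment of each customer to a route that contains it. No route may be assigned more than $c$ customers. The number of routes is not prescribed.

\begin{theorem}
Fix $k$ and $\eps>0$. A polynomial-time $\alpha$-approximation for metric TSP yields a polynomial-time $(\alpha+\eps)$-approximation for the instances with at most $kc$ customers.
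\end{theorem}
\begin{proof}
Two routes that each serve at most $c/2$ customers can be concatenated. So some optimal solution has at most $2k$ routes, and we use $2k$ vehicles. We normalize as in Section~\ref{sec:routing}. Now the depot is the only terminal, so $\Lambda\le\OPT$ is the weight of a minimum spanning tree and no edge is added. The deleted edges lie on no shortest path. We have $M\le2\Lambda$, and rounding costs $O(k\delta)\OPT$.

We use the sparsifiers of Theorem~\ref{thm:hierarchy} and the same tours $C_X$. In place of a workload, each vertex has an integer demand, and a center inherits the total demand of its cluster. A demand may be split integrally among the visiting vehicles, and each vehicle serves at most $c$ units.

When a solution is projected, each vehicle keeps the units it served. Summing \eqref{eq:visits}, \eqref{eq:tour}, and \eqref{eq:travel} gives
\[
\alpha\sum_a\travel'_a+\sum_Xw(C_X)\le\alpha\sum_a\travel_a+\sum_a\Delta_a ,
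\]
with $\Delta_a$ as in \eqref{eq:Delta}. We apply this in both rounds and try all stopping times. For one choice, the optimum in $H_3$ plus the lengths of all tours $C_X$ of both rounds is at most $(\alpha+O(k\delta))\OPT$.

To lift a solution, list the demand units of $X$ in the order of their first visits on $C_X$. Cut the list into consecutive blocks whose sizes are the amounts served by the vehicles at $p(X)$. Each vehicle makes a detour from $p(X)$ along its block. The detours cost at most $w(C_X)+4k\sigma(X)$ in total, and the number of units served by each vehicle is unchanged. Together with the connections to the depot, the two lifts cost the lengths of the tours plus $O(k\delta M)$.

Finally, the instance on $H_3$ can be solved exactly in polynomial time. In the dynamic program of Appendix~\ref{sec:dp}, replace the fractions $z_a(v)$ by integer amounts that sum to the demand of $v$. Keep a shortest partial plan for each signature and each of the at most $n^{2k}$ vectors of served amounts. At the root, take the shortest valid plan that respects the capacities. Choosing $\delta=\Theta(\eps/k)$ complet
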